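\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,booktabs}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[equation]{Remark}
\numberwithin{equation}{section}

\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\C{\mathbb C}\def\A{\mathbb A}
\def\F{\mathbb F}\def\K{\mathbb K}\def\OO{\mathcal O}\def\EE{\mathcal E}
\def\m{\mathfrak m}\def\jj{\mathfrak j}\def\eps{\varepsilon}
\def\GL{{\rm GL}}\def\Hom{{\rm Hom}}\def\Ind{{\rm Ind}}\def\Ord{{\rm Ord}}
\def\pr{{\rm pr}}\def\Frob{{\rm Frob}}
\def\br{\boldsymbol\rho}\def\cc{\mathbf c}\def\dd{\mathbf d}
\def\Sel{\mathsf S}\def\sA{\mathsf A}\def\cA{\mathcal A}\def\cK{\mathcal K}\def\cS{\mathcal S}

\begin{document}

\title[Eisenstein cohomology and the Bloch--Kato conjecture]{On the Eisenstein cohomology of unitary groups and the Bloch--Kato conjecture for Rankin--Selberg products}
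\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\tau$ and $\Pi$ be conjugate self-dual cuspidal representations of cohomological type of $\GL_k$ and $\GL_m$ over a CM field. The central value $L(\frac12,\tau\times\Pi^\vee)$ decides whether the pair contributes residual Eisenstein cohomology to a unitary group. We prove, with no relation imposed between $k$ and $m$, that this value is non-zero if and only if the Bloch--Kato Selmer group of the associated $p$-adic representation vanishes. We assume that $p$ is split and ordinary, that the Galois images are large and that the weights satisfy a gap condition. For the vanishing of the Selmer group we also assume that some quadratic twist has central value zero, which can be ensured by a condition at one place. The proof uses no Euler system and no period formula.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
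\tableofcontents

\section*{Introduction}

\noindent The constant term of an Eisenstein series involves a quotient of $L$-functions. Restriction to the boundary of an arithmetic manifold realizes this quotient as a map between cohomology groups with integral structures, and it is a guiding idea of Harder that this should tie special values to Galois cohomology. The central value is the delicate case, being the only critical value that can vanish.

For unitary groups, Grobner \cite{Gro} has shown what the central value means for cohomology. Let $\tau\otimes\sigma$ be a cohomological cuspidal datum on the Levi factor $\GL_k\times U(m)$ of a unitary group, with $\tau$ conjugate self-dual of the appropriate sign, and let $\Pi$ be the base change of $\sigma$, assumed generic. Then the Eisenstein series yields non-zero residual classes at $s=\frac12$ exactly when $L(\frac12,\tau\times\Pi^\vee)\ne0$. He leaves the arithmetic of these classes to a future study of Eisenstein congruences. Over a CM field $E$ the pair $(\tau,\Pi)$ has a $p$-adic Galois representation $V$ of dimension $km$ and weight $-1$, and the conjecture of Bloch and Kato \cite{BK} predicts that
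\begin{equation*}\tag{BK}
L(\tfrac12,\tau\times\Pi^\vee)\neq0\quad\Longleftrightarrow\quad H^1_f(E,V)=0 .
\end{equation*}
This paper proves (BK) for pairs of arbitrary ranks, under the following assumptions. The field $E$ contains an imaginary quadratic field, $\Pi$ is cuspidal, $p$ is completely split and ordinary, the Galois images are large, and $V$ has no Hodge type $(-1,0)$. The last condition is automatic in the setting of \cite{Gro}. The precise list is (H1)--(H4) in \S\ref{s:reps}. One direction needs a further hypothesis, stated below.

Our first result, Thm.\ \ref{thm:div}, is a divisibility. We twist $\tau$ by tamely ramified characters of $p$-power order and pass to a limit in the manner of Taylor and Wiles. The ratios $L(\frac12)/L(\frac32)$ of the twists then define an element $\cc$ of a regular local ring, and the Selmer groups of the twists define a square matrix $\sA$ over the same ring. We show that $\cc$ divides a power of $\det\sA$. This gives the implication ``$\Leftarrow$'' in (BK). The ratio appears in the Eisenstein cohomology of $\GL_n$, $n=k+m$. We place that cohomology in the boundary of the Shimura variety of $U(n,n)$, in a non-dominant $p$-adic weight, in such a way that a zero of $\cc$ forces a congruence with cusp forms.

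Our second result, Thm.\ \ref{thm:main}, is the main one. It gives the implication ``$\Rightarrow$'', provided that the central value of \emph{some} admissible quadratic twist vanishes. This implication is an upper bound for a Selmer group, and such bounds usually come from Euler systems. Here it is deduced from the first result. A computation of tame height pairings shows that the twisting characters can be chosen so as to make $\det\sA$ \emph{irreducible}. Then $\cc$ is either a unit or divisible by $\det\sA$. The vanishing twist excludes the first alternative over a quadratic extension of $E$, and we descend.

Our third result makes the theorem concrete. By Lem.\ \ref{lem:sign}, a vanishing twist exists if $km[E:\Q]/2$ is odd. It also exists if $k$ is even, $m$ is odd, and at one inert place $\tau$ is Steinberg and $\Pi$ is unramified. In Thm.\ \ref{thm:ex} we verify all hypotheses for products ${\rm Sym}^{k-1}f_1\otimes{\rm Sym}^{m-1}f_2$ of symmetric powers of newforms, for every even $k$ and every odd $m$.

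The closest earlier result on ``$\Rightarrow$'' is that of Liu, Tian, Xiao, Zhang and Zhu \cite{LTXZZ}, for $|k-m|=1$ and minimal weights. It rests on Gan--Gross--Prasad periods, hence on interlacing weights. See \cite{Kato,BSV} for $\GL_2\times\GL_1$ and \cite{CZ} for Friedberg--Jacquet periods. We know of no earlier result for general $(k,m)$, and we impose no interlacing. For $k=1$, the implication ``$\Leftarrow$'' goes back to Skinner--Urban \cite{SU} and, for root number $-1$, to Bella\"iche--Chenevier \cite{BC}; see also \cite{Mun}.

Several of our tools are borrowed. The cohomological interpretation of the ratio is due to Harder and Raghuram \cite{HR,Rag}; for its integral aspects see \cite{NR}, and \cite{Ber} for $n=2$. Moving the cohomology of $\GL_n$ to a chosen degree on $U(n,n)$ by means of ordinary parts is an idea of \cite{ACC}, based on \cite{Hau}. The passage from congruences to Selmer classes is that of Ribet and Wiles \cite{Rib,Wil}, in the form of \cite{BC}. Tame heights are due to Mazur and Tate \cite{MT}. Patching near a point of characteristic zero appears in \cite{Pan,NT}, and tame group algebras are also used in the recent work on $p$-converse theorems discussed in \cite{Notes}.

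Finally, we record what is not proved. We say nothing at non-ordinary primes. The gap condition excludes the weights of \cite{LTXZZ}, so their theorem is not a special case of ours. We have also not been able to remove the hypothesis on quadratic twists; see Rem.\ \ref{rem:V}.

\section{Preliminaries and notation}

\subsection{Number fields}
Let $F$ be totally real of degree $f$, and let $E$ be its composite with an imaginary quadratic field. Let $c\in G_F$ be a complex conjugation and $\delta$ the character of $E/F$. Fix a prime $p$ that splits completely in $E$ and an isomorphism $\overline\Q_p\cong\C$, which we suppress. Let $\K/\Q_p$ be a sufficiently large finite extension, with integers $\OO$ and residue field $\F$. The cyclotomic character is $\eps=\omega\langle\eps\rangle$, with $\omega$ of order $p-1$. Uniformizers correspond to geometric Frobenius elements, so $\eps$ corresponds to $\|\cdot\|$. For $w\mid p$, a character of $G_{E_w}$ has \emph{exponent} $e$ if it agrees with $\eps^e$ on an open subgroup of inertia.

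\subsection{Automorphic and Galois representations}\label{s:reps}
Let $\tau$ and $\Pi$ be unitary conjugate self-dual cuspidal representations of $\GL_k(\A_E)$ and $\GL_m(\A_E)$, with $k,m\ge1$, and put $n=k+m$. We suppose that at each complex embedding their parameters are $\bigoplus_i(z/\bar z)^{a_i}$ and $\bigoplus_j(z/\bar z)^{b_j}$, with distinct $a_i\in\frac m2+\Z$ and distinct $b_j\in\frac{m-1}2+\Z$.

Let $\rho_\tau$ and $\rho_\Pi$ be the Galois representations with the same $L$-functions as $\tau\|\cdot\|^{1-m/2}$ and $\Pi\|\cdot\|^{(1-m)/2}$. They satisfy local-global compatibility, and $\tau$, $\Pi$ are everywhere tempered \cite[Thm.\ 2.1.1]{BLGGT}, \cite{Car}. The pairings which identify them with twists of their conjugate duals are symmetric \cite{BCsign}. Put
$$V=\rho_\tau\otimes\rho_\Pi^\vee,\qquad\text{so that}\qquad L(s,V)=L(s+\tfrac12,\tau\times\Pi^\vee),\qquad{}^cV\cong V^\vee(1).$$
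Our standing hypotheses are the following.
\begin{itemize}
\item[(H1)] $|a_i-b_j|\ge\frac32$ for all $i,j$ and all embeddings.
\item[(H2)] At each $w\mid p$, $\tau$ and $\Pi$ are unramified, and $\rho_\tau$, $\rho_\Pi$ are upper triangular with strictly decreasing exponents. The $n$ exponents of $\rho_\tau\oplus\rho_\Pi$ are distinct modulo $p-1$. If $F=\Q$, we also ask that no other $k$ of them have the same sum modulo $p-1$ as those of $\rho_\tau$.
\item[(H3)] $\bar\rho_\tau$ and $\bar\rho_\Pi$ are absolutely irreducible on $G_{E(\zeta_p)}$, and some element of this group has $n$ distinct eigenvalues on $\bar\rho_\tau\oplus\bar\rho_\Pi$. There is a prime $\ell_0\ne p$, completely split in $E$, above which $\tau$, $\Pi$ are unramified and $\bar\rho_\tau\oplus\bar\rho_\Pi$ is \emph{generic}: its Frobenius eigenvalues satisfy $z_i/z_j\ne\ell_0$ for $i\neq j$.
\item[(H4)] $V$ is absolutely irreducible and has no non-zero symmetric $G_E$-pairing $V\times V\to\K(1)$.
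\end{itemize}
Note that $p>n$ by (H2). We call a quadratic character $\eta$ of $G_F$ \emph{admissible} if it is trivial at all places above $p\ell_0\infty$ and is ramified at some place where $E/F$, $\tau$ and $\Pi$ are unramified. Let $E'/E$ be the corresponding quadratic extension. It is again a CM field. Because of the ramification condition, (H1)--(H4) also hold for $(\tau\otimes\eta,\Pi)$ and for the base change of $(\tau,\Pi)$ to $E'$. For the same reason, $V\cong V^\vee(1)$ holds over $E'$ only if it holds over $E$.

\subsection{An auxiliary twist}\label{s:twist}
Choose a large prime $\ell_1>p$ which does not divide the order of the image of $\bar\rho_\tau\oplus\bar\rho_\Pi\oplus\bar\eps$. By Chebotarev's theorem there is a Dirichlet character $\xi_0$ of order $\ell_1$ and large prime conductor with $\xi_0(p)\ne1\ne\xi_0(\ell_0)$. Let $\xi=\xi_0\eps^{(p-1)\nu_0}$, for an integer $\nu_0$ to be fixed in Lem.\ \ref{lem:sel}. Put
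$$\rho_1=\rho_\tau\otimes\xi,\qquad\rho_2=\rho_\Pi\otimes\xi,\qquad n_1=k,\qquad n_2=m,$$
and write $\rho^*={}^c\rho^\vee\otimes\eps^{1-2n}$ for any $\rho$. Then
\begin{equation}\label{eq:star}
\rho_1^*\cong\rho_1\otimes\xi^{-2}\eps^{m-1-2n},\qquad\rho_2^*\cong\rho_2\otimes\xi^{-2}\eps^{m-2n}.
\end{equation}
The $\ell_1$-primary part of an eigenvalue of $\bar\rho_i$ is given by $\xi_0$, and that of an eigenvalue of $\bar\rho_i^*$ by $\xi_0^{-1}$. In particular $\bar\rho_1\oplus\bar\rho_2\oplus\bar\rho_1^*\oplus\bar\rho_2^*$ is generic above $\ell_0$.

Fix a finite set $S\not\ni\ell_0$ of rational primes containing $p$ and all primes ramified in $E$, $\tau$, $\Pi$ or $\xi_0$. Fix also a finite set $S'\ni\ell_0$ of further primes, which will be enlarged once, in the proof of Prop.\ \ref{prop:phi}.

\subsection{Tame data}
A \emph{tame datum} is a pair $(Q,\psi)$ as follows.
\begin{itemize}
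\item $Q$ is a finite $c$-stable set of places $w$ of $E$ of degree one. Each lies over a prime $\ell\notin S\cup S'$ with $\ell\equiv1\bmod p$ and $\xi_0(\ell)\ne1$, and $\Frob_w$ has $n$ distinct eigenvalues on $\bar\rho_1\oplus\bar\rho_2$.
\item $\psi=(\psi_1,\dots,\psi_g):G_E\to\Delta=(\Z/p^N)^g$ is a homomorphism, unramified outside $Q$.
\end{itemize}
We allow $Q=\emptyset$ and $g=0$. An object is called \emph{constant} if it does not depend on the tame datum.

Let $\Gamma=1+p\Z_p$ and $R=\OO[\Delta][[\Gamma]]$. This is a quotient of $\Lambda=\OO[[y_0,y_1,\dots,y_g]]$, where $1+y_0$ generates $\Gamma$. Let $x:R\to\OO$ be the augmentation and $\Psi=[\psi][\langle\eps\rangle]:G_E\to R^\times$. We put $\br_1=\rho_1\otimes\Psi$ and $\br_2=\rho_2\otimes R$.

\subsection{Two lists of characters}\label{s:lists}
For $w\mid p$, the \emph{short list} consists of the $n$ diagonal characters of $\br_1\oplus\br_2$ at $w$, ordered by decreasing exponent of their specializations at $x$. By (H1), we get the same order if $\rho_1$ is replaced by $\rho_1\eps^{-1}$. Hence the pattern in which $\br_1$ and $\br_2$ alternate at $cw$ is the reverse of that at $w$.

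If $\chi$ is the $a$-th diagonal character of $\br_i$, its \emph{twin} $\chi'$ is the $a$-th diagonal character of $\br_i^*$. The \emph{long list} arises from the short one by the substitution
\begin{equation}\label{eq:long}
\chi\mapsto(\chi',\chi)\ \text{ for $\chi$ in }\br_1,\qquad\chi\mapsto(\chi,\chi')\ \text{ for $\chi$ in }\br_2 .
\end{equation}
Thus $\br_1^*\oplus\br_2$ occupies the odd positions.

For $w\in Q$, the restriction of $\br_1\oplus\br_2$ to $G_{E_w}$ is a sum of characters, and the short list is any ordering of them. The long list is the short list at $w$, followed by the reversed and starred short list at $cw$.

In all cases the long list at $cw$ is the reversed and starred long list at $w$, and its $2n$ members are distinct modulo $\m_R$.

\subsection{Selmer complexes}
Consider
$$W_0=\Hom(\br_2,\br_1),\qquad W_1=\Hom(\br_1^*,\br_1),\qquad W_2=\Hom(\br_2,\br_2^*).$$
We extend $W_1$ and $W_2$ to $G_F$ by letting $c$ act as minus the transpose. For $w\mid p$, let $W_{i,w}^+\subset W_i$ consist of the maps that respect the filtrations indexed by the positions in the long list. Define
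$$\Sel_0={\rm Cone}\Big(R\Gamma(G_{E,S\cup Q},W_0)\to\bigoplus_{w\mid p}R\Gamma(E_w,W_0/W_{0,w}^+)\Big)[-1],$$
and define $\Sel_1$, $\Sel_2$ in the same way over $F$. These are perfect complexes of $R$-modules whose formation commutes with change of coefficients \cite{Nek}.

\begin{lem}\label{lem:sel}
\begin{enumerate}
\item The complexes $\Sel_i\otimes_x\OO$ are constant.
\item The only cohomology groups of $\Sel_0\otimes_x\K$ are $H^1=H^1_f(E,V)$ and $H^2=H^1_f(E,V^\vee(1))^\vee$. They have the same dimension.
\item For all but finitely many $\nu_0$ we have $H^1(\Sel_i\otimes_x\K)=0$ for $i=1,2$.
\end{enumerate}
\end{lem}
\begin{proof}
At $w\in Q$, Frobenius has no eigenvalue $1$ on $W_i\otimes\F$ and acts trivially on $\F(1)$. So the local cohomology vanishes there, which gives (1). By purity, $V$ has no local cohomology away from $p$. At $w\mid p$, the exponents of $V_w^+$ are $\ge2$ and those of $V/V_w^+$ are $\le-1$. Hence $H^0(E_w,V/V^+_w)=0$ and $H^1_f(E_w,V)=H^1(E_w,V_w^+)$. Now (2) follows from Poitou--Tate duality and ${}^cV\cong V^\vee(1)$.

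For (3), we use \eqref{eq:star} and the symmetry of the pairings to write
$$W_i\otimes_x\K={\rm ad}\,\rho_i\otimes\theta_i\langle\eps\rangle^{t_i}.$$
Here ${\rm ad}\,\rho_i$ has its usual extension to $G_F$, the integer $t_i$ is $\pm2(p-1)\nu_0$ plus a fixed integer, and $\theta_i$ is $\xi_0^{\pm2}$ times a fixed power of $\omega\delta$. The subspace $W^+_{i,w}$ consists of the strictly upper triangular endomorphisms. By semicontinuity over $\OO[[\Gamma]]$, it suffices to prove the vanishing with $t_i$ replaced by $0$.

The character $\theta_i$ is totally even, so it cuts out a totally real cyclic extension $F_i/F$. Since $p,\ell_1>n$, Clifford theory and (H3) show that $\rho_i$ stays irreducible over $EF_i(\zeta_{p^\infty})$. Under this condition Thorne \cite[Introduction]{Tho} proves that $H^1_f(F_i,{\rm ad}\,\rho_i)=0$. Our group embeds in that one. Indeed, $H^0(E_w,W_i/W_{i,w}^+)=0$ because the long list is residually multiplicity free. Classes coming from $W_{i,w}^+$, whose exponents are positive, lie in $H^1_g$. Finally, purity gives $H^1_g=H^1_f$ above $p$ and $H^1=H^1_f$ elsewhere.
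\end{proof}

\noindent We fix $\nu_0$ as in (3).

\section{Kostant data}

\subsection{Ordinary cohomology}\label{s:ord}
Let $G$ be a product of groups ${\rm Res}_{E/F}\GL_a$ and quasi-split unitary groups $U(b,b)$. Let $\Sigma$ be the set of places of $F$ above $p$ or below $Q$. Then $G(F_\Sigma)$ is a product of general linear groups. Let $TU$ be its upper triangular Borel subgroup, with integral points $T_0U_0$, and let $T^+\subset T$ be the monoid contracting $U_0$. Outside $\Sigma$ we use a level $K^\Sigma$ which is hyperspecial outside $S$ and is a fixed, sufficiently small principal congruence subgroup at $S\setminus\{p\}$.

Let $Y$ be a locally closed union of strata of the Borel--Serre compactification for $G$. Let $\pi(Y)$ be the direct limit, over all levels, of its complexes of compactly supported cochains modulo a large power of $p$. This is a complex of smooth $G(\A_f)$-modules. For the stratum $Y_P$ of a parabolic $P=LN$, and for its closure, we have
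$$\pi(Y_P)=\Ind_P^G\pi(X_L),\qquad\pi(\overline Y_P)=\Ind_P^G\pi(\overline X_L),$$
where induction is unnormalized and $X_L$ is the space for $L$; see \cite[\S5.4]{ACC}, \cite[\S4.1]{CN}. Write $\Ord\,\pi$ for $R\Gamma(U_0,\pi)$ with the Hecke action of $T^+$ inverted.

Suppose given a list $(\chi_1,\chi_2,\dots)$ of $R$-valued Galois characters for each factor of $G(F_\Sigma)$. Define $\mathsf u:T\to R^\times$ by $\mathsf u(t)=\prod_a(\chi_a\eps^{a-1})(t_a)$. For an $R$-module $M$ of finite length, let $C(Y,M)$ be the direct summand of
$$R\Gamma\big(K^\Sigma T_0,\ \Ord\,\pi(Y)\otimes^{\bf L}M(\mathsf u^{-1})\big)$$
on which $T$ acts unipotently, localized at a given maximal ideal of the unramified Hecke algebra. Its cohomology is denoted $H^q(Y,M)$. Thus supports are compact, which matters only when $Y$ is not closed. We use the following known results.

\begin{itemize}
\item[(F1)] \emph{Hida theory} \cite[\S5.2]{ACC}, \cite[\S6]{KT}. We have $C(Y,M)=C(Y)\otimes^{\bf L}_RM$ for a perfect complex $C(Y)$, and we use this to define $C(Y,M)$ for all $M$. Suppose $\mathsf u^{-1}|_{T_0}$ acts on $M$ as the lowest weight of an algebraic representation $\EE_\mu$ times a smooth character. Then $C(Y,M)$ is the corresponding summand of the ordinary cohomology with coefficients in $\EE_\mu\otimes M$, at an Iwahori level with that nebentypus.

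\item[(F2)] \emph{Galois representations} \cite{Sch}, \cite[\S\S2.3--2.4]{ACC}. Hecke eigensystems in the mod $p$ cohomology of $\GL_a$ and $U(b,b)$ are attached to semisimple representations of $G_E$ of dimension $a$ and $2b$. On a stratum one gets the sum of the representations of the blocks of $L$, each twisted by a fixed power of $\eps$, together with the stars of the linear blocks in the unitary case. We absorb these twists into the labelling of the blocks. This is harmless, because multiplication by $\chi\circ\det$ twists all data for $\GL_a$ by a global character $\chi$.

\item[(F3)] \emph{Local-global compatibility} \cite[Thms.\ 3.1.1, 5.5.1]{ACC}. Suppose that the complex for $\GL_{n_i}$, localized at $\bar\rho_i$, is non-zero for some lists. Then the list at $w$ reduces to an ordering of the constituents of $\bar\rho_i|_{G_{E_w}}$. For $w\mid p$ this is stated there for $F\neq\Q$.

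\item[(F4)] \emph{Vanishing} \cite{CS}, in the form of \cite[Thm.\ 1.3]{Kos}. At a maximal ideal which is generic above $\ell_0$, the mod $p$ cohomology of $U(b,b)$ vanishes in degrees $<fb^2$, and its compactly supported cohomology vanishes in degrees $>fb^2$. By d\'evissage the same holds with coefficients $M$.

\item[(F5)] \emph{Taylor--Wiles places} \cite[\S5]{KT}, \cite[\S6.5]{ACC}. Let $G=\GL_a$ with $a\le n$, and let the lists at $Q$ order the $a$ distinct residual Frobenius eigenvalues. If $\Delta$ acts trivially on $M$, then $C(Y,M)$ is naturally isomorphic to the complex for $Q=\emptyset$. No irreducibility is needed here: the mod $p$ Iwahori--Hecke algebra is $\F[\Z^a\rtimes\mathfrak S_a]$, and over a free $\mathfrak S_a$-orbit the spherical idempotent is equivalent to the idempotent of any one point.

\item[(F6)] \emph{Cuspidal range} \cite[\S2.4]{ACC}. Let $D_i$ be the $\OO$-complex for $\GL_{n_i}$, $\rho_i$ and $Q=\emptyset$. It is the same with or without compact supports. Its rational cohomology is cuspidal and lies in the degrees $f\binom{n_i}2\le q\le f\binom{n_i+1}2-1$. The eigensystem of $\rho_i$ occurs in each of these degrees.
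\end{itemize}
Fix $c_0$ such that $p^{c_0}$ kills the torsion in the cohomology of $D_1$ and $D_2$.

\subsection{Ordinary parts of induced representations}
A Kostant representative for $P$ at $\Sigma$ is a way of distributing, at each place of $\Sigma$, the positions of the list among the blocks of $L$. Call a pair of positions $a<b$ \emph{upright} if $a$ lies in an earlier block than $b$. Let $\nu$ be the total number of upright pairs at the places above $p$.

\begin{lem}\label{lem:geom}
If $\pi(Y)=\Ind_P^G\pi(Y_L)$, then $C(Y,M)$ has a finite filtration indexed by the Kostant representatives. It is functorial in $Y_L$ and $M$, and equivariant for the unramified Hecke algebra of $L$. Each graded piece is a sum of a constant number of copies of $C(Y_L,M)[-\nu]$, where each block receives the sublist assigned to it.
\end{lem}
\begin{proof}
For the Siegel parabolic this is \cite[\S5.3]{ACC}, following \cite{Hau}. We recall the argument, which is general. Outside $\Sigma$ use Mackey's formula and the Iwasawa decomposition. At $\Sigma$, filter by the Bruhat cells $PwU$. The monoid $T^+$ contracts supports into $PwU_0$, so only functions supported there matter for $\Ord$. By Shapiro's lemma their $U_0$-cohomology is that of $\pi(Y_L)$ under
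$$P\cap wU_0w^{-1}=(L\cap U_0)\ltimes N_w .$$
The group $N_w$ acts trivially, and is built from the integral root groups of the upright pairs.

Consider one root group, with root $\gamma$. Above $p$, the Hecke action of $t$ is $|\gamma(t)|^{-1}$ on $H^0$, which is nilpotent for contracting $t$, and is $\eps^{-1}(\gamma(t))$ on $H^1$. At $Q$ there is only $H^0$, with action $|\gamma(t)|^{-1}=\eps^{-1}(\gamma(t))$. Let $T_w^+\supset wT^+w^{-1}$ be the monoid contracting $L\cap U_0$ and $N_w$. Inverting either monoid has the same effect, and $T_w^+$ contains a central element of $L$ that strictly contracts $N_w$. So only the top cohomology of $N_w$ survives. We obtain $\Ord\,\pi(Y_L)[-\nu]$, twisted by the product of the $\eps^{-1}(t_a/t_b)$ over the upright pairs. Comparing with the definition of $\mathsf u$ gives the sublists, up to the twists of (F2).
\end{proof}

\subsection{The contributing representatives}
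Let $X$ be the compactified space for $\GL_n$. We use it with the short lists, localized at $\bar\rho_1\oplus\bar\rho_2$. The complexes of its closed faces of types $(k,m)$ and $(m,k)$ make up two summands: $B_1$, on which the blocks carry $(\bar\rho_1,\bar\rho_2)$, and $B_2$, on which they carry $(\bar\rho_2,\bar\rho_1)$. If $k=m$, both belong to the same face.

For $U(n,n)$ we use the long lists and localize at $\bar\rho_1\oplus\bar\rho_2\oplus\bar\rho_1^*\oplus\bar\rho_2^*$. Let $P_a$ be the maximal parabolic with Levi factor $\GL_a\times U(n-a,n-a)$, and let $Z=\overline Y_{P_n}$. Put
$$d=fn^2,\qquad q_*=fkm+\Big(f\tbinom{k+1}2-1\Big)+f\tbinom m2 .$$

\begin{prop}\label{prop:kostant}
\begin{enumerate}
\item Each $B_i$ is a sum of copies of $(D_1\otimes D_2)[-fkm]\otimes_\OO R$, with the Hecke action on $D_1$ twisted by $\Psi$. The number of copies is constant and the same for $i=1,2$.
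\item $H^{q_*}(X,M)$ is a direct summand of $H^{d-1}(Z,M)$, functorially in $M$, compatibly with Hecke operators and with restriction to the faces of $X$.
\item $p^{c_0}$ kills the part of $H^d(Y_{P_k},M)$ on which the block $\GL_k$ carries $\bar\rho_1$. It also kills the part of $H^{d-1}(\overline Y_{P_m},M)$ on which the block $\GL_m$ carries $\bar\rho_2$.
\end{enumerate}
\end{prop}
\begin{proof}
We claim that in each case only one Kostant representative contributes. This can be tested with $M=\F$. By the action of the centre, the product of the characters received by a linear block is the determinant of its residual representation. Comparing $\ell_1$-primary parts, we see that a block carrying $\bar\rho_1$, $\bar\rho_2$ or $\bar\rho_1\oplus\bar\rho_2$ receives no starred character. This settles $P_n$. A block carrying $\bar\rho_i$ receives exactly the characters of $\br_i$, by (F3), or by the last clause of (H2) if $F=\Q$ and $w\mid p$. As this holds at both $w$ and $cw$, the claim follows.

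Twins are adjacent in the long list. So \eqref{eq:long} gives the following numbers of upright pairs.
\begin{center}
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{cccc}
\toprule
group & parabolic & first block & $\nu$\\
\midrule
$\GL_n$ & $(k,m)$, $(m,k)$ & $\bar\rho_1$, resp.\ $\bar\rho_2$ & $fkm$\\
$U(n,n)$ & $P_n$ & $\bar\rho_1\oplus\bar\rho_2$ & $f\binom n2+fm$\\
$U(n,n)$ & $P_k$ & $\bar\rho_1$ & $2fkm+f\binom k2$\\
$U(n,n)$ & $P_m$ & $\bar\rho_2$ & $2fkm+f\binom{m+1}2$\\
\bottomrule
\end{tabular}
\end{center}
Twisting by $\Psi\circ\det$ and (F5) identify the complex of a block carrying $\br_i$ with $D_i\otimes R$. This gives (1). Part (2) holds because $q_*+f\binom n2+fm=d-1$.

For (3), split $D_i$ into its free and torsion cohomology and use the K\"unneth formula. By (F4) and (F6), the free part contributes in the first case only in degrees at most
$$2fkm+f\tbinom k2+\Big(f\tbinom{k+1}2-1\Big)+fm^2=d-1,$$
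and in the second case only in degrees at least
$$2fkm+f\tbinom{m+1}2+f\tbinom m2+fk^2=d.\qedhere$$
\end{proof}

\section{Eisenstein series on $\GL_n$}

\subsection{Intertwining operators}
We first recall the complex theory; compare \cite{HR,Rag}.

\begin{prop}\label{prop:classical}
Let $\pi'$, $\pi''$ be everywhere tempered cuspidal representations of $\GL_a(\A_E)$ and $\GL_{n-a}(\A_E)$. Let $I$ be normalized induced from $\pi'\|\cdot\|^{s_0+1/2}\otimes\pi''\|\cdot\|^{s_0}$, and let $I'$ be induced from the same factors in the opposite order. Suppose that $I_\infty$ has the infinitesimal character of $\EE_\mu^\vee$. Write $H_\infty\otimes I_f$ and $H'_\infty\otimes I'_f$ for the corresponding isotypic parts of the $\EE_\mu$-cohomology of the faces of $X$.

Then restriction maps the generalized Hecke eigenspace of $I$ in the $\EE_\mu$-cohomology of $X$ isomorphically onto $H_\infty\otimes I_f$, in every degree. Restriction to $H'_\infty\otimes I_f'$ is then given by
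$$\frac{L^{\mathcal T}(\frac12,\pi'\times\pi''^\vee)}{L^{\mathcal T}(\frac32,\pi'\times\pi''^\vee)}\cdot M_\infty\otimes\bigotimes_{w\in\mathcal T}M_w$$
on vectors that are spherical outside a finite set $\mathcal T$ of finite places. The standard operators $M_w$ are isomorphisms. So is $M_\infty:H_\infty\to H'_\infty$, which depends only on $E$ and the archimedean data.
\end{prop}
\begin{proof}
By \cite{Fra,FS} and the Jacquet--Shalika classification of isobaric sums, the eigenspace is the $(\mathfrak g,K_\infty)$-cohomology of the space spanned by the Laurent coefficients at $s=\frac12$ of the Eisenstein series attached to $\pi'\otimes\pi''$. These series are holomorphic there \cite{MW}. The first summand of the constant term therefore identifies that space with $I\otimes S(\check{\mathfrak a})$. The cohomology of this module is $H_\infty\otimes I_f$ \cite[\S7.4]{Fra}, and restriction to the faces is computed by constant terms.

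The second summand of the constant term is the global intertwining operator, which has the stated factorization. For tempered data on general linear groups, induction with exponent difference $\frac12$ is irreducible at every place. So all local operators are holomorphic and invertible at $s=\frac12$. In particular the archimedean one is an isomorphism on $I_\infty\otimes S(\check{\mathfrak a})$, hence on cohomology. Since $s-\frac12$ acts as zero on $H_\infty$, the other factors may be evaluated at $\frac12$.
\end{proof}

The next lemma isolates an eigenspace with denominators that are uniform in the tame datum.

\begin{lem}\label{lem:unif}
Let $z:R\to\OO$ be an $\OO$-algebra homomorphism. Let $u:C\to C'$ be a morphism of perfect $R$-complexes which commutes with given endomorphisms $t$ of $C$ and $C'$. Suppose that $t$ kills the kernel and cokernel of $H^*(u\otimes_z\OO)$. Then there is a monic $\Phi\in R[Y]$ with $z(\Phi)=Y^e$ such that $\Phi(t)$ kills the kernel and cokernel of $H^*(u\otimes M)$ for all $M$. The exponent $e$ depends only on the ranks of minimal models of $C$ and $C'$.
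\end{lem}
\begin{proof}
Extend $t$ to the cone of $u$. After applying $z$, the map $t^2$ kills the cohomology of the cone. So $t^4$ is null-homotopic, as $\OO$ is a discrete valuation ring. Lifting the homotopy, we see that over $R$ the map $t^4$ is homotopic to a chain map with entries in $\ker z$. If $\Phi_0$ is the characteristic polynomial of that map, take $\Phi(Y)=\Phi_0(Y^4)$.
\end{proof}

\subsection{Interpolation of the ratio}
Define $\cc\in\overline\Q_p[\Delta]$ by requiring, for all characters $\chi$ of $\Delta$,
\begin{equation}\label{eq:c}
\chi(\cc)=\frac{L^{S\cup Q}(\frac12,(\tau\otimes\chi\psi)\times\Pi^\vee)}{L^{S\cup Q}(\frac32,(\tau\otimes\chi\psi)\times\Pi^\vee)}.
\end{equation}
The Euler factors at $Q$ are $p$-adic units. So $x(\cc)$ is a unit times a constant, and this constant is zero if and only if $L(\frac12,\tau\times\Pi^\vee)=0$.

Let $H_i^q$ be the largest torsion-free quotient of $H^q(B_i\otimes_x\OO)$ on which the Hecke algebra of the Levi factor acts through the eigenvalues of $\rho_1$ and $\rho_2$. Complexes over $\OO$ split. So $p^{c_0}$ times the projection lifts to a Hecke-equivariant morphism of complexes, and Prop.\ \ref{prop:kostant}(1) extends it to
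$$\pr_i:B_i\longrightarrow\bigoplus_qH^q_i[-q]\otimes_\OO R .$$
The Hecke algebra of $\GL_n$ acts on the target through the $R$-valued eigensystem $\lambda$ of $\br_1\oplus\br_2$. By (F6), $H_1^{q_*}$ and $H_2^{q_*}$ have the same constant rank $h\ge1$. Choosing bases and composing with restriction, we obtain maps $H^{q_*}(X,M)\to M^h$, again written $\pr_i$. Finally put
$$\cK(M)=\ker\big(H^{q_*}(X,M)\to H^{q_*}(B_2\otimes M)\big).$$

\begin{prop}\label{prop:phi}
For each tame datum there are $\alpha\in R$, $\beta\in\OO[\Delta]$ and $\phi\in M_h(R)$, with $x(\alpha)$ and $x(\beta)$ non-zero constants, such that the following hold.
\begin{enumerate}
\item For all $M$, we have $\alpha\phi\cdot\pr_1\cK(M)=0$ and $\alpha^2\ker(\phi|M^h)\subset\pr_1\cK(M)$.
\item Under $\Delta\to1$, the image of $\det\phi/\alpha^h$ in ${\rm Frac}\,\OO[[\Gamma]]$ is non-zero, and is constant up to $\OO[[\Gamma]]^\times$.
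\item Under $\Gamma\to1$, the element $\dd=\alpha\beta\cc$ lies in $\OO[\Delta]$ and divides $\beta^{2h}\det\phi$.
\end{enumerate}
\end{prop}
\begin{proof}
Consider the morphisms $\pr_1$ on $C(X)$ and $\pr_2$ on $B_2$. At $x$ they are constant by (F5). Rationally they are isomorphisms on the generalized eigenspace of $x\circ\lambda$, by (F1) and Prop.\ \ref{prop:classical}. So there is a constant Hecke operator $t$, with $x(\lambda(t))\ne0$, to which Lem.\ \ref{lem:unif} applies for both. We choose it at level $Q=\emptyset$ and add the primes it involves to $S'$.

Let $\theta$ be the product of the two resulting operators $\Phi(t)$, and put $\alpha=\lambda(\theta)$. Since $\alpha$ kills the cokernel of $\pr_1$, there is a linear map $\mathsf E:R^h\to H^{q_*}(X,R)$ with $\pr_1\circ\mathsf E=\alpha$. Put $\phi=\pr_2\circ\mathsf E$.

(1) For $\zeta\in H^{q_*}(X,M)$, the class $\alpha\zeta-\mathsf E(\pr_1\zeta)$ lies in $\ker\pr_1$, so it is killed by $\theta$. Applying $\pr_2$ gives
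\begin{equation}\label{eq:graph}
\alpha^2\pr_2\zeta=\alpha\phi\,\pr_1\zeta .
\end{equation}
This proves the first assertion. If $\phi v=0$, the restriction of $\mathsf E(v)$ to $B_2$ lies in $\ker\pr_2$. Hence $\theta\mathsf E(v)\in\cK(M)$, and its image under $\pr_1$ is $\alpha^2v$.

(2) By \eqref{eq:graph}, $\phi/\alpha$ is determined by the maps $\pr_1$ and $\pr_2$ on $H^{q_*}(X,\OO[[\Gamma]])$. These are constant up to the choice of bases, by (F5). For the non-vanishing take $Q=\emptyset$ and $g=0$, and let $x'$ be the point at which $\Psi=\eps^{-1}\omega$. Its weight is dominant by \S\ref{s:lists}. At $x'$, Prop.\ \ref{prop:classical} applies with the two blocks exchanged. By Lem.\ \ref{lem:unif}, the kernel of $\pr_2$ on $H^{q_*}(X,R)$ is therefore killed by some $\theta'$ with $\lambda(\theta')\ne0$. If $\phi v=0$, then $\theta'\mathsf E(v)=0$. So $\lambda(\theta')\alpha v=0$ and $v=0$.

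(3) We work over $R_0=\OO[\Delta]$, where the weight is classical. Let $\mathcal L_i$ be defined like $H_i^{q_*}\otimes R_0$, at Iwahori level above $p$ but without the ordinary projector. The proof of Prop.\ \ref{prop:kostant}(1), applied at $Q$ alone, gives $\mathcal L_i=\mathcal L_{i,0}\otimes R_0$ with a constant lattice $\mathcal L_{i,0}$. At a character $\chi$ of $\Delta$, an element of $\mathcal L_{i,0}$ specializes to the product of three things:
\begin{itemize}
\item the flat section through it at $S\cup\infty$, where $\chi\psi$ is unramified;
\item the spherical vectors outside $S\cup Q$;
\item at each $w\in Q$, the specialization of a generator of the rank one $R_0$-module which the short list cuts out of the principal series over $R_0$.
\end{itemize}

For $w\in Q$, the operator $M_w$ is a product of rank one integrals. Each is a finite sum plus a geometric series, whose ratio $z$ is a quotient of two Frobenius eigenvalues. As $z\not\equiv1$, the operator is defined over $R_0$. Modulo the maximal ideal, its composite with the opposite operator is a product of factors
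$$\frac{(1-\ell^{-1}z)(1-\ell^{-1}z^{-1})}{(1-z)(1-z^{-1})}\equiv1 .$$
So $M_w$ is an isomorphism over $R_0$, and maps generator to generator.

On flat sections, the operator at $S\cup\infty$ is a constant matrix of rational functions in the variables $\chi\psi(\Frob_w)$, for $w$ above $S$. We may assume that its coefficients lie in $\K$. It is regular and invertible whenever the variables are roots of unity. Choose a common denominator for this matrix and its inverse that does not vanish at $(1,\dots,1)$, and let $\beta$ be its value at the elements $[\psi(\Frob_w)]$.

All these operators commute with the ordinary projector. So Prop.\ \ref{prop:classical}, applied at every $\chi$, gives $\phi=\alpha\cc\,\mathsf N$ with $\beta\mathsf N$ and $\beta\mathsf N^{-1}$ in $M_h(R_0)$. The identities $\phi\cdot\beta\mathsf N^{-1}=\dd$ and $\beta^2\phi=\dd\cdot\beta\mathsf N$ prove (3).
\end{proof}

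\section{Eisenstein congruences on $U(n,n)$}

\subsection{The congruence ideal}
Fix a tame datum and an integer $l\ge1$, and put $\bar R=R/\m_R^l$. By \eqref{eq:star} and \eqref{eq:long}, the long lists do not have dominant weight. But modulo $\m_R^l$ a weight matters only modulo $p^l(p-1)$. So we may choose a \emph{regular} dominant weight, and a quotient $R'=\OO[\Delta\times\Gamma/\Gamma^{p^{l'}}]$ of $R$ surjecting onto $\bar R$, such that (F1) applies to all $\bar R$-modules. In this weight and with coefficients $R'$, let $H_!$ be the image of $H^d_c\to H^d$ on the localized ordinary summands for $U(n,n)$. It is torsion-free by (F4).

Through the Siegel stratum, $\lambda$ defines an eigensystem for $U(n,n)$. We let
$$\jj=\lambda({\rm Ann}\,H_!)\subset\bar R,$$
the annihilator being taken in the unramified Hecke algebra over $R'$.

\begin{prop}\label{prop:lift}
For every quotient $M$ of $\bar R$, the module $p^{2c_0}\jj\cdot\pr_1\cK(M)$ is contained in the image of $\pr_1\cK(\bar R)$.
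\end{prop}
\begin{proof}
Let $\partial$ be the Borel--Serre boundary for $U(n,n)$. Let $t\in{\rm Ann}\,H_!$ and $\zeta\in\cK(M)$. By Prop.\ \ref{prop:kostant}(2), we may view $\zeta$ in $H^{d-1}(Z,M)$.

\emph{Step 1: $p^{c_0}\zeta$ extends to $\partial$.} The obstruction lies in $H^d(\partial\setminus Z,M)$. Every stratum outside $Z$ has a non-trivial unitary block. Since our residual representation has length four, (F2) shows that such a stratum contributes only if it has a single linear block, and this block is irreducible. Thus only $Y_{P_a}$ with $a\in\{k,m\}$ contributes.

The component of the obstruction in $H^d(Y_{P_a},M)$ is obtained by restricting $\zeta$ to $Z\cap\overline Y_{P_a}$ and applying the connecting map of the pair $(\overline Y_{P_a},Z\cap\overline Y_{P_a})$. The first map is induced from restriction to the face of type $(a,n-a)$ of $X$. The second is induced from the Levi factor of $P_a$, so it commutes with the Hecke operators of the block $\GL_a$. As $\zeta\in\cK(M)$, only the summand $B_1$ occurs. So $a=k$ and the block carries $\bar\rho_1$. By Prop.\ \ref{prop:kostant}(3), $p^{c_0}$ kills the obstruction.

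\emph{Step 2: $t$ kills the cokernel of $H^{d-1}(\partial,\bar R)\to H^{d-1}(\partial,M)$.} Let $M'$ be $\bar R$ or $M$. By (F4) we have, on the Shimura variety,
$$H^{d-1}(\partial,M')=\ker\big(H^d_c(M')\to H^d(M')\big),\qquad H^d_c(M')=H^d_c(R')\otimes M'.$$
A class in $H^{d-1}(\partial,M)$ therefore lifts to $H^d_c(R')$. Multiplying the lift by $t$ kills its image in $H^d(R')$, and hence in $H^d(\bar R)$.

\emph{Step 3.} So there is a class in $H^{d-1}(\partial,\bar R)$ whose restriction to $Z$ reduces to $p^{c_0}t\zeta$. Let $\zeta'\in H^{q_*}(X,\bar R)$ be the component of this restriction. The image of $\zeta'$ in the cohomology of $B_2$ can be computed by restricting to $\overline Y_{P_m}$ first. It therefore comes from the part of $H^{d-1}(\overline Y_{P_m},\bar R)$ on which $\GL_m$ carries $\bar\rho_2$. By Prop.\ \ref{prop:kostant}(3), $p^{c_0}\zeta'\in\cK(\bar R)$. Its image under $\pr_1$ reduces to $p^{2c_0}\lambda(t)\pr_1\zeta$.
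\end{proof}

\subsection{Extension classes}

\begin{prop}\label{prop:ribet}
There is a constant $e$, also independent of $l$, with the following property. If $s\in\bar R$ kills $H^1(\Sel_i\otimes M)$ for $i=0,1,2$ and all finite $\bar R$-modules $M$, then $s^e\in\jj$.
\end{prop}
\begin{proof}
We may assume $H_!\ne0$. Let $A$ be the image of the Hecke algebra in ${\rm End}(H_!)$. It is a reduced, finite flat, local $\OO$-algebra, and it has an ideal $J$ with $A/J=\bar R/\jj$.

As the weight is regular, each $\overline\Q_p$-point of $A$ comes from a cusp form whose base change is an isobaric sum of conjugate self-dual cuspidal representations \cite{Shin}, \cite[Thm.\ 2.3.3]{ACC}. Its Galois representation $r$ is pure. It has a symmetric pairing whose adjoint satisfies
\begin{equation}\label{eq:pol}
r(g)^\dagger r(cgc)=\eps^{1-2n}(g),
\end{equation}
by \cite{BCsign}. Above $p$ it is upper triangular with strictly decreasing exponents, and its diagonal is residually the long list \cite[\S5.4]{ACC}.

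Let $\mathcal F$ be the product of copies of $\overline\Q_p$ indexed by the points of $A$, and let $\cS\subset M_{2n}(\mathcal F)$ be the image of $A[G_E]$. It is a generalized matrix algebra with blocks indexed by $1,2,1^*,2^*$; see \cite[\S\S1.4--1.5]{BC} and \cite[Thm.\ 2.22]{Che}. The entries of block $(i,j)$ range over a finite $A$-module $\cA_{ij}\subset\mathcal F$. We have $\cA_{ii}=A$ and $\cA_{ij}\cA_{ji}\subset J$ for $i\ne j$, and modulo $J$ the diagonal blocks are $\br_1,\br_2,\br_1^*,\br_2^*$. Since $p$ is odd, we may choose the idempotents to be permuted by $\dagger$ \cite[\S1.8]{BC}, and the bases of the starred blocks dual to those of the others. Then $\dagger$ transposes block $(i,j)$ into block $(j^*,i^*)$. Put
$$\mathcal B=\bigoplus_{i\in\{1,2^*\},\ j\in\{1^*,2\}}\cA_{ij}.$$

\emph{The $A$-module $\mathcal B$ is faithful.} Otherwise some $r$ has a subrepresentation $r'$ which is residually $\bar\rho_1^*\oplus\bar\rho_2$. At every $w\mid p$, it has the diagonal characters in the odd positions. So $\det r'/\det(r/r')$ has positive exponent at every $w\mid p$. Such a character has non-zero weight, which contradicts purity.

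\emph{The classes.} For $i\neq j$ put
$$\mathcal B_{ij}=\cA_{ij}\Big/\Big(J\cA_{ij}+\sum_{u\ne i,j}\cA_{iu}\cA_{uj}\Big).$$
Block $(i,j)$ defines an $\cS$-module $\mathcal M$, which is an extension of $\br_j\otimes A/J$ by $\br_i\otimes\mathcal B_{ij}$. An element that kills the class of $\mathcal M$ kills $\mathcal B_{ij}$. To see this, extend the coboundary relation linearly to $\cS$ and evaluate it on block $(i,j)$.

Let $w\mid p$. The image $\cS_w$ of $A[G_{E_w}]$ contains orthogonal idempotents $f_1,\dots,f_{2n}$, with sum $1$, belonging to the $2n$ distinct residual characters. Checking at each point of $A$ gives $f_a\cS_wf_b=0$ for $a>b$. So the submodules $(f_1+\dots+f_a)\mathcal M$ are $G_{E_w}$-stable, and they induce the given filtrations on the two ends of $\mathcal M$. A linear splitting commuting with the $f_a$ then yields a cocycle whose values on $G_{E_w}$ respect the filtrations.

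For $j=i^*$, equation \eqref{eq:pol} says that the cocycle $\kappa$ of $\mathcal M$ satisfies $\kappa(cgc)=-{}^t\kappa(g)$. So its class descends to $G_F$. Hence the classes for $(i,j)=(1,2)$, $(1,1^*)$, $(2^*,2)$ come from $H^1$ of $\Sel_0$, $\Sel_1$, $\Sel_2$, with coefficients $\mathcal B_{ij}$. Moreover $\mathcal B_{2^*1^*}=\mathcal B_{12}$. It follows that $s$ kills $\mathcal B_{ij}$ for all four summands of $\mathcal B$.

\emph{Conclusion.} Lift $s$ to $A$. For a summand $\cA_{ij}$ of $\mathcal B$, let $i'$ and $j'$ be the other members of $\{1,2^*\}$ and $\{1^*,2\}$. We have shown that
$$s\cA_{ij}\subset J\cA_{ij}+\cA_{ii'}\cA_{i'j}+\cA_{ij'}\cA_{j'j}.$$
After three applications, each term contains $J$, $\cA_{ii'}\cA_{i'i}$ or $\cA_{jj'}\cA_{j'j}$. So $s^3\mathcal B\subset J\mathcal B$.

For all $i\ne j$, the dual of $\mathcal B_{ij}\otimes\F$ embeds in $H^1(G_{E,S\cup Q},\Hom(\bar\rho_j,\bar\rho_i))$. This group is constant, as in Lem.\ \ref{lem:sel}(1). By Nakayama's lemma, $\cA_{ij}$ is generated by products of lifts of generators of such modules, along paths from $i$ to $j$ without repetition. So $\mathcal B$ is generated by a constant number $e_0$ of elements. As $\mathcal B$ is faithful, its Fitting ideal is zero. Thus $s^{3e_0}$ lies in ${\rm Fitt}_{A/J}(\mathcal B/J\mathcal B)=0$.
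\end{proof}

\section{Selmer groups}

\subsection{A divisibility}\label{s:limit}
Take a sequence of tame data with fixed $g$ and $N\to\infty$. For each $l$ we have $R/\m_R^l=\Lambda/\m_\Lambda^l$ once $N$ is large. By Lem.\ \ref{lem:sel}(1), the $\Sel_i$ have minimal models of constant rank which specialize at $x$ to fixed complexes. Since $\Lambda$ is compact, we may pass to a subsequence along which their differentials converge, as do $\alpha$, $\beta$, $\phi$ and $\dd$. We use the same letters for the limits.

Let $\Lambda_x$ be the localization of $\Lambda$ at $\ker x$, and let $\mathsf R=\Lambda_x/(y_0)$. The ring $\mathsf R$ is regular local, with graded ring $\K[y_1,\dots,y_g]$. Define
$$\cc=\dd/(\alpha\beta)\in\mathsf R .$$
This is a unit if and only if $L(\frac12,\tau\times\Pi^\vee)\ne0$. By Lem.\ \ref{lem:sel}(2),
$$\Sel_0\otimes\Lambda_x\simeq\big[\Lambda_x^r\xrightarrow{\ \sA\ }\Lambda_x^r\big],\qquad r=\dim H^1_f(E,V),$$
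in degrees $1$ and $2$, where $\sA$ has entries in the maximal ideal. If $r=0$, then $\det\sA=1$.

\begin{thm}\label{thm:div}
In $\mathsf R$, the element $\cc$ divides a power of $\det\sA$.
\end{thm}
\begin{proof}
By Lem.\ \ref{lem:sel}(3), the minimal models of $\Sel_1$ and $\Sel_2$ over $\Lambda_x$ vanish in degree $1$. Clearing denominators, we find $s\in\Lambda$, equal to $\det\sA$ up to $\Lambda_x^\times$, which on each $\Sel_i$ is homotopic to a map vanishing in degree $1$. So $s$ kills $H^1(\Sel_i\otimes M)$ for all $M$.

Fix $l$, and take $N$ so large that all objects agree with their limits over $\bar R=\Lambda/\m_\Lambda^l$. Then $s^e\in\jj$ by Prop.\ \ref{prop:ribet}. Let $v$ be a column of the adjugate of $\phi$, and let $M=\bar R/(\det\phi)$. Then $\phi v=0$ in $M^h$, so $\alpha^2v\in\pr_1\cK(M)$ by Prop.\ \ref{prop:phi}(1). By Prop.\ \ref{prop:lift} and Prop.\ \ref{prop:phi}(1) again, there is $v'\in\bar R^h$ with
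$$\alpha\phi v'=0,\qquad v'\equiv p^{2c_0}s^e\alpha^2v\pmod{\det\phi}.$$
Letting $l\to\infty$, compactness gives such a $v'$ in $\Lambda^h$. By Prop.\ \ref{prop:phi}(2), $\alpha\det\phi$ is non-zero in the domain $\Lambda$, so $v'=0$. Thus $p^{2c_0}s^e\alpha^2\phi^{-1}$ has entries in $\Lambda$, and $\det\phi$ divides $(p^{2c_0}s^e\alpha^2)^h$. Now set $y_0=0$ and apply Prop.\ \ref{prop:phi}(3), which passes to the limit. The elements $p$, $\alpha$, $\beta$ are units in $\mathsf R$.
\end{proof}

\subsection{Tame heights}
By Lem.\ \ref{lem:sel}(2), the coefficient of $y_i$ in the linear part of $\sA$ is a bilinear form on $H^1_f(E,V)\times H^1_f(E,V^\vee(1))$. Let $\mathcal W$ be the space of all such forms if $V\not\cong V^\vee(1)$, and the space of symmetric ones if $V\cong V^\vee(1)$.

\begin{prop}\label{prop:heights}
There is a sequence of tame data, with $\psi$ locally trivial above $S$, for which the linear part of $\sA$ modulo $y_0$ is $\sum_{i=1}^gy_iZ_i$, where $Z_1,\dots,Z_g$ is a basis of $\mathcal W$.
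\end{prop}
\begin{proof}
Choose cocycles $\kappa_a$ and $\kappa'_b$, for $1\le a,b\le r$, representing bases of the two Selmer groups. Take $\kappa'_a=\kappa_a$ in the self-dual case. After scaling, they come from the integral Selmer complex and from its dual. The class of $\kappa_a\cup\kappa_b'$ in $H^2(G_{E,S},\K(1))$ is locally trivial, hence zero. After scaling again, we have $\kappa_a\cup\kappa'_b=dz_{ab}$ with a continuous cochain $z_{ab}:G_{E,S}\to\OO(1)$. Let $z=(z_{ab})$.

\emph{Commutators.} Let $E_\infty$ be the field cut out by $\rho_1\oplus\rho_2\oplus\eps$. For $g_1,g_2\in G_{E_\infty}$, the equation for $dz$ gives
\begin{equation}\label{eq:comm}
z_{ab}([g_1,g_2])=\langle\kappa_a(g_2),\kappa_b'(g_1)\rangle-\langle\kappa_a(g_1),\kappa_b'(g_2)\rangle .
\end{equation}
The Lie algebra of ${\rm Gal}(E_\infty/E)$ is reductive. Its centre acts by a non-zero character on each irreducible constituent of $V$ and of $V^\vee(1)$, because the weight is non-zero. So this Galois group has no $H^1$ with values in either representation, and the cocycles stay linearly independent on $G_{E_\infty}$.

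As $V$ is absolutely irreducible, their joint values on $G_{E_\infty}$ span $V^r\oplus V^\vee(1)^r$, or $V^r$ in the self-dual case. In the latter case the pairing on $V$ is alternating by (H4), so \eqref{eq:comm} is symmetric in $a$ and $b$. In both cases the matrices \eqref{eq:comm} span $\mathcal W$. Choose commutators $\gamma_1,\dots,\gamma_g$ such that the $z(\gamma_i)$ form a basis.

\emph{The characters.} By (H3) and the choice of $\xi_0$, there is $\sigma\in G_{E(\zeta_{p^\infty})}$ with $\xi_0(\sigma)\ne1$ and with distinct eigenvalues on $\bar\rho_1\oplus\bar\rho_2$. Fix $N$. Take a finite quotient of $G_{E,S}$ through which all our representations and cochains factor modulo $p^N$, as well as representatives of all classes in $H^1(G_{E,S},\mu_{p^N})$. For each $i$ choose places $w_i$, $w_i'$ of degree one whose Frobenius elements in this quotient are $\gamma_i\sigma$ and $\sigma$. We take them over distinct primes outside $S\cup S'$.

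Every $u\in H^1(G_{E,S},\mu_{p^N})$ satisfies $u(\gamma_i\sigma)=u(\sigma)$. Fix a generator of $\mu_{p^N}$. By Poitou--Tate duality there is $\psi_i:G_E\to\Z/p^N$, locally trivial above $S$ and ramified only at $w_i$ and $w_i'$, such that for unramified local classes $u$
$${\rm inv}_{w_i}(\psi_i\cup u)=u(\Frob_{w_i}),\qquad{\rm inv}_{w'_i}(\psi_i\cup u)=-u(\Frob_{w_i'}).$$
These places and their conjugates, with $\psi=(\psi_i)$, form a tame datum.

\emph{The linear term.} Modulo $p^N$, the coefficient of $y_i$ in the differential of $\Sel_0$ induces cup product with $\psi_i$. By associativity, the duality pairing of $\psi_i\cup\kappa_a$ with $\kappa'_b$ is, up to sign, the pairing of $\psi_i$ with the compactly supported class $\kappa_a\cup\kappa'_b$. That is,
$$\pm\sum_{w}{\rm inv}_w\big(\psi_i\cup(z_{ab}-z_{ab,w})\big),$$
where $w$ runs over $Q$ and the places above $S$, and $z_{ab,w}$ is the local trivialization of $\kappa_a\cup\kappa'_b$ given by the Selmer conditions.

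The places above $S$ contribute nothing, since $\psi_i$ is trivial there. At $w\in Q$ we have $z_{ab,w}=-\kappa_a\cup v_w$, where $v_w=(\Frob_w-1)^{-1}\kappa'_b(\Frob_w)$. This cochain is unramified, so only $w_i$ and $w'_i$ contribute. Its values at $\Frob_{w_i}$ and $\Frob_{w_i'}$ agree, because $\gamma_i$ acts trivially and is killed by the cocycles. So the sum is
$$z_{ab}(\gamma_i\sigma)-z_{ab}(\sigma)=z_{ab}(\gamma_i)\pmod{p^N}.$$
In the limit we get $Z_i=\pm z(\gamma_i)$.
\end{proof}

\subsection{The main result}

\begin{thm}\label{thm:main}
Let $E$ be a CM field containing an imaginary quadratic field, and let $p$ split completely in $E$. Let $k,m\geq1$, and let $\tau$ and $\Pi$ be conjugate self-dual cuspidal representations of $\GL_k(\A_E)$ and $\GL_m(\A_E)$ as in \S\ref{s:reps}, satisfying {\rm(H1)--(H4)}. Let $V=\rho_\tau\otimes\rho_\Pi^\vee$.
\begin{enumerate}
\item If $L(\frac12,\tau\times\Pi^\vee)=0$, then $H^1_f(E,V)\ne0$.
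\item Suppose that
\begin{equation*}\tag{V}
L(\tfrac12,(\tau\otimes\eta)\times\Pi^\vee)=0\quad\text{for some admissible quadratic character }\eta .
\end{equation*}
If $L(\frac12,\tau\times\Pi^\vee)\ne0$, then $H^1_f(E,V)=0$.
\end{enumerate}
\end{thm}
\begin{proof}
(1) Apply Thm.\ \ref{thm:div} with $Q=\emptyset$ and $g=0$, so that $\mathsf R=\K$. Since $\cc=0$, we get $\det\sA=0$ in $\K$. Hence $r\ge1$.

(2) Let $E'/E$ be defined by $\eta$, with non-trivial automorphism $\varsigma$. We consider three pairs: $(\tau,\Pi)$ and $(\tau\otimes\eta,\Pi)$ over $E$, and their common base change to $E'$. We mark the associated objects by $+$, by $-$ and by a prime. We use the same $\xi$, $S$ and $S'$ for all three.

Apply Prop.\ \ref{prop:heights} over $E'$, obtaining characters $\psi_1,\dots,\psi_g$ for each $N$. Enlarge the set of places so that it is stable under $\varsigma$. Over $E'$ we use the $2g$ characters $\psi_i$ and ${}^\varsigma\psi_i$, with variables $y_i$ and $y'_i$. Over $E$ we use the places below and the $g$ corestrictions of the $\psi_i$. These restrict to $\psi_i+{}^\varsigma\psi_i$. Pass to a subsequence as in \S\ref{s:limit} for all three pairs.

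The linear part of $\sA'$ is $\sum_i(y_iZ_i+y_i'\,{}^\varsigma Z_i)$, and its values fill $\mathcal W'$. By (V), $\cc'$ is not a unit, so $r'\ge1$ by Thm.\ \ref{thm:div}. The determinant is an irreducible polynomial, both on all matrices and on symmetric matrices. So $\det\sA'$ has irreducible initial form, and is a prime element of the regular local ring $\mathsf R'$. The non-unit $\cc'$ divides a power of it. Therefore
\begin{equation}\label{eq:reverse}
\det\sA'\ \text{ divides }\ \cc'.
\end{equation}

Now apply the homomorphism $\mathsf R'\to\mathsf R$ sending $y_i$ and $y_i'$ to $y_i$. By \eqref{eq:c} and the factorization of $L$-functions under base change, it sends $\cc'$ to $\cc_+\cc_-$. Indeed, with denominators cleared this identity holds in $\OO[\Delta]$ for each $N$, hence in the limit. By Shapiro's lemma, it sends $\sA'$ to $\sA_+\oplus\sA_-$, up to a change of bases. So \eqref{eq:reverse} shows that $\det\sA_+$ divides $\cc_+\cc_-$. By hypothesis $\cc_+$ is a unit, and by Thm.\ \ref{thm:div} $\cc_-$ divides a power of $\det\sA_-$. Hence
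\begin{equation}\label{eq:last}
\det\sA_+\ \text{ divides a power of }\ \det\sA_- .
\end{equation}

The linear part of $\sA_+\oplus\sA_-$ is $\sum_iy_i(Z_i+{}^\varsigma Z_i)$. Its values fill the $\varsigma$-invariants of $\mathcal W'$, which are $\mathcal W_+\oplus\mathcal W_-$. So the initial forms of $\det\sA_+$ and $\det\sA_-$ are non-zero polynomials, of degrees $r_+$ and $r_-$, in independent sets of linear forms. Taking initial forms in \eqref{eq:last} forces $r_+=0$.
\end{proof}

\begin{cor}\label{cor:res}
Let $G$ be a unitary group for $E/F$ in $m+2k$ variables, of $F$-rank at least $k$. Let $\tau\widehat\otimes\sigma$, at the point $s=\frac12$, represent an associate class for the parabolic $P_k$ of $G$ and a coefficient module $\EE_\mu$, in the sense of \cite{Gro}. Assume that $\tau$ is conjugate self-dual and $\epsilon$-distinguished in the sense of that paper. Assume also that $\Pi=BC(\sigma)$ is cuspidal, and that {\rm(H2)--(H4)} and {\rm(V)} hold. Then this class supports non-zero residual Eisenstein cohomology if and only if $H^1_f(E,V)=0$.
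\end{cor}
\begin{proof}
The infinitesimal character $\{a_i\pm\frac12,b_j\}$ is regular and integral, which gives (H1). By the pole criterion and the main theorem of \cite{Gro}, residual classes exist if and only if $L(\frac12,\tau\times\Pi^\vee)\neq0$. Apply Thm.\ \ref{thm:main}.
\end{proof}

\noindent The corollary inherits from \cite{Gro} a dependence on the endoscopic classification for unitary groups.

\begin{rem}[The role of (V)]\label{rem:V}
Hypothesis (V) is used only to know that $\cc'$ is not a unit. One might try to force a zero through an Euler factor at a place of $Q$. But these places have norm $1$ modulo $p$, so the Euler factors at $\frac12$ and $\frac32$ are congruent, and Eisenstein cohomology sees only their ratio.
\end{rem}

\subsection{Examples}
Hypothesis (V) can be obtained from root numbers.

\begin{lem}\label{lem:sign}
Hypothesis {\rm(V)} holds in each of the following cases.
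\begin{enumerate}
\item $km$ is odd, and $-1$ fails to be a local norm from $E$ at some finite place of $F$. The latter is automatic if $[F:\Q]$ is odd.
\item One of $k$, $m$ is even and the other is odd. At some inert place, the representation of even rank is an unramified twist of the Steinberg representation and the other one is unramified.
\end{enumerate}
\end{lem}
\begin{proof}
The symmetric pairings of \S\ref{s:reps} make $W=\Ind_{G_E}^{G_F}V$ symplectic with multiplier $\eps$. For a quadratic character $\eta_v$, put
$$e_v(\eta_v)=\epsilon(W_v\otimes\eta_v)\,\eta_v(-1)^{\dim W/2}.$$
The global root number of $W\otimes\eta$ is $\prod_ve_v(\eta_v)$, and $e_v=1$ identically where $W$ is unramified. Suppose $e_{v_0}$ is non-constant at a finite place $v_0\nmid p\ell_0$. By weak approximation, there is an admissible $\eta$ with prescribed component at $v_0$ which is trivial at the other ramified places of $W$. So the sign $-1$ occurs.

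In case (1) we have $W\otimes\delta\cong W$, so $e_v(\delta_v)=\delta_v(-1)e_v(1)$. The product of the $\delta_v(-1)$ over the finite places is $(-1)^{[F:\Q]}$.

In case (2), $e_{v_0}(\eta_{v_0})=1$ for ramified $\eta_{v_0}$. On the other hand, the parameter of $V$ at $v_0$ is the tensor product of the Steinberg parameter and an unramified conjugate-orthogonal parameter of odd dimension. The trivial character occurs in the latter with odd multiplicity. So $W$ contains the untwisted Steinberg parameter an odd number of times, and $e_{v_0}(1)=-1$.
\end{proof}

We end with a family in which all hypotheses can be checked.

\begin{thm}\label{thm:ex}
Let $f_1$, $f_2$ be non-CM newforms of trivial character and the same weight $\mathsf w\ge4$. Suppose that some prime $\ell$ divides the level of $f_1$ exactly once and does not divide the level of $f_2$. Let $k$ be even and $m$ odd, and let $W$ be the Tate twist of weight $-1$ of ${\rm Sym}^{k-1}\rho_{f_1}\otimes{\rm Sym}^{m-1}\rho_{f_2}$. Let $E/\Q$ be abelian and contain an imaginary quadratic field. If $[E:\Q]=2$, assume $\mathsf w-1>\min(k,m)$.

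Then, for every sufficiently large $p$ that splits completely in $E$ and at which $f_1$ and $f_2$ are ordinary,
$$L(0,W/E)\ne0\quad\Longleftrightarrow\quad H^1_f(E,W)=0 .$$
\end{thm}
\begin{proof}
The symmetric powers are automorphic \cite{NTsym}. Let $\tau$ and $\Pi$ be their base changes to $E$, so that $V=W|_{G_E}$. The differences $a_i-b_j$ are odd multiples of $\frac{\mathsf w-1}2$, which gives (H1).

For large $p$, the exponents are distinct modulo $p-1$. Exchanging $u$ exponents of $\rho_\tau$ for $u$ exponents of $\rho_\Pi$ changes twice their sum by $-u$ modulo $\mathsf w-1$. Since $1\le u\le\min(k,m)$, this gives the last clause of (H2).

For large $p$, the image of $G_{E(\zeta_{p^\infty})}$ under $\rho_{f_1}\times\rho_{f_2}$ contains a conjugate of ${\rm SL}_2(\Z_p)^2$ \cite{Loe}. So the required irreducibility holds, and (H4) follows because $W$ is symplectic. Let $z$ be a primitive root modulo $p$. The element with both components ${\rm diag}(z,z^{-1})$ has $n$ distinct eigenvalues. Any completely split $\ell_0\equiv1\bmod p$ with this Frobenius is generic, so (H3) holds.

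For (V), run the first paragraph of the proof of Lem.\ \ref{lem:sign} with $W|_{G_F}$ in place of the induced representation. At a place above $\ell$ its conductor exponent is $(k-1)m$, which is odd. So the unramified quadratic twist changes the sign there, and $L(0,W\otimes\eta/F)=0$ for some admissible $\eta$. This $L$-function is a factor of the one over $E$, and the other factor is entire. Now apply Thm.\ \ref{thm:main}.
\end{proof}

\end{document}
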